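\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\FI}{\mathbf{I}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\lr}[1]{\langle #1\rangle}

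\begin{document}

\title[Boltzmann equation in scaling-critical space]{Global well-posedness in spatially scaling-critical space for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Boltzmann equation with cutoff hard potentials is shown to have a unique global solution near a Maxwellian when the initial distribution is nonnegative and the perturbation is small in the scaling-critical space $L^2_\xi\dot H^{1/2}_x$, or in $L^2_\xi(L^2_x\cap L^3_x)$. In $L^2_\xi L^3_x$ the perturbation depends continuously on the data and tends to zero. The best previous Sobolev result required $H^s_x$ with $s>1$. The index $1/2$ is sharp: for a class of kernels including hard spheres, and any $s<1/2$, there are arbitrarily small data in $L^2_\xi H^s_x$ for which no global solution exists in the perturbation class. We also extend the energy--dissipation theorem of Duan, Liu and Xu, with no sign condition, from $B^{3/2}_{2,1}$ to the endpoint space $B^1_{2,1}$.
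\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For general data of finite entropy, the Boltzmann equation is known to have renormalized solutions \cite{DL}. Near a Maxwellian it has a unique global solution, provided that the perturbation is small in a sufficiently strong norm. How weak this norm may be in the space variable is a long-standing question. Duan, Liu and Xu \cite{DLX} reached the Besov space $B^{3/2}_{2,1}$, which is the limit of methods that rely on an embedding into $L^\infty_x$. For hard spheres, Chen, Shen and Zhang \cite{CSZ26} recently reached $H^s_x$ with $s>1$. The scaling of the equation points instead to $\dot H^{1/2}_x$ and $L^3_x$. In this paper we prove global existence, uniqueness and stability at that level, and we show that it cannot be lowered.

The equation for the distribution $F(t,x,\xi)$, with $t\geq0$ and $x,\xi\in\R^3$, is
\begin{equation}\label{B}
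\pa_tF+\xi\cdot\na_xF=Q(F,F)=\int_{\R^3\times\S^2}|\xi-\xi_*|^\ga B_0(\theta)\,(F_*'F'-F_*F)\,d\xi_*d\om .
\end{equation}
Here $F_*,F',F_*'$ are the values of $F$ at $\xi_*$ and at
$$
\xi'=\xi-((\xi-\xi_*)\cdot\om)\om,\qquad \xi_*'=\xi_*+((\xi-\xi_*)\cdot\om)\om,
$$
and $\cos\theta=\om\cdot(\xi-\xi_*)/|\xi-\xi_*|$. The kernel is nonzero and satisfies the assumptions of \cite{DLX}:
$$
0\leq\ga\leq1,\qquad 0\leq B_0(\theta)\leq C|\cos\theta|.
$$
Let $\mu=(2\pi)^{-3/2}e^{-|\xi|^2/2}$ and $F=\mu+\mu^{1/2}f$. Then
\begin{equation}\label{eq}
\pa_tf+\xi\cdot\na_xf+Lf=\Ga(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
where $L$ and $\Ga$ are recalled in Section \ref{s.bil}. We write $\FP$ for the orthogonal projection of $L^2_\xi$ onto $\ker L$.

To state the main result, set
$$
X=L^2_\xi L^3_x,\qquad Y=L^2_\xi L^3_x+L^2_\xi L^4_x,
$$
and, with $\hat f_0$ the Fourier transform in $x$,
$$
\|f_0\|_*=\|f_0\|_X+\Big(\int_{\R^6}\min\{|k|,1\}\,|\hat f_0(k,\xi)|^2\,dkd\xi\Big)^{1/2}.
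$$
Notice that
\begin{equation}\label{emb}
\|f_0\|_*\lesssim\|f_0\|_{L^2_\xi\dot H^{1/2}_x}\qquad\text{and}\qquad
\|f_0\|_*\lesssim\|f_0\|_{L^2_\xi(L^2_x\cap L^3_x)}.
\end{equation}
Strong solutions are defined in Section \ref{s.not}.

\begin{theorem}\label{main}
There exist $\eps_0,C>0$ with the following property. If
$$
\mu+\mu^{1/2}f_0\geq0,\qquad \|f_0\|_*\leq\eps_0,
$$
then \eqref{eq} has a unique global strong solution $f\in C([0,\infty);X)$. It satisfies $\mu+\mu^{1/2}f\geq0$ and
\begin{equation}\label{main.est}
\sup_{t\geq0}\big\{\|f(t)\|_X+(1+t)^{1/8}\|f(t)\|_Y\big\}\leq C\|f_0\|_*,\qquad
\lim_{t\to\infty}\|f(t)\|_X=0 .
\end{equation}
On the set of such data, with the topology of $X$, the map $f_0\mapsto f$ is continuous into $C([0,T];X)$ for every $T>0$.
\end{theorem}

The exponents $1/2$ and $3$ in \eqref{emb} are optimal.

\begin{theorem}\label{sharp}
Suppose also that $B_0(\theta)\geq c|\cos\theta|$ for some $c>0$, as for hard spheres. There is a nonnegative $g\in C_c^\infty(\R^6)$ such that, for all large $\la$, problem \eqref{eq} with
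$$
f_0(x,\xi)=\la g(\la x,\xi)
$$
has no strong solution on $[0,1/\la]$. As $\la\to\infty$, these data tend to zero in $L^2_\xi H^s_x$ for every $s<1/2$, and in $L^2_\xi L^p_x$ for every $1\leq p<3$.
\end{theorem}

The last result concerns the Chemin--Lerner functionals of \cite{DLX}, taken at regularity $s$:
$$
\CE^s_T(f)=\|f\|_{\widetilde L^\infty_T\widetilde L^2_\xi(B^s_x)},\quad
\CD^s_T(f)=\|\na_x\FP f\|_{\widetilde L^2_T\widetilde L^2_\xi(B^{s-1}_x)}
+\|\nu^{1/2}\{\FI-\FP\}f\|_{\widetilde L^2_T\widetilde L^2_\xi(B^s_x)} .
$$

\begin{theorem}\label{besov}
There exist $\eps_1,C>0$ such that, whenever $\|f_0\|_{\widetilde L^2_\xi(B^1_x)}\leq\eps_1$, problem \eqref{eq} has a unique global strong solution. For $1\leq s\leq3/2$ and $T>0$,
\begin{equation}\label{besov.est}
\CE^s_T(f)+\CD^s_T(f)\leq C\|f_0\|_{\widetilde L^2_\xi(B^s_x)}.
\end{equation}
It is also the only distribution solution for which $\CE^1_T+\CD^1_T$ is finite. In this norm it is a Lipschitz function of $f_0\in\widetilde L^2_\xi(B^1_x)$, uniformly in $T$. If $\mu+\mu^{1/2}f_0\geq0$, then $\mu+\mu^{1/2}f\geq0$.
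\end{theorem}

Some comments are in order. Theorem \ref{besov} with $s=3/2$ contains \cite[Theorem 1.1]{DLX}, and the $B^{3/2}_{2,1}$ norm of the data may now be arbitrarily large. Theorem \ref{main} removes a full derivative from the hypothesis of \cite{DLX}. By the second inequality in \eqref{emb}, it also covers unbounded data with no differentiability at all. The physical condition $F_0\geq0$ is essential to its proof.

Equation \eqref{B} and the norm of $L^2_\xi\dot H^{1/2}_x$ are invariant under $F\mapsto\la F(\la t,\la x,\xi)$. The same norm is critical for the hydrodynamic scaling. Indeed, $F=\mu+\varepsilon\mu^{1/2}g$ solves $\varepsilon\pa_tF+\xi\cdot\na_xF=\varepsilon^{-1}Q(F,F)$ exactly when $\varepsilon g(\varepsilon^2t,\varepsilon x,\xi)$ solves \eqref{eq}. Thus, for $F_0\geq0$, smallness of $g(0)$ in $L^2_\xi\dot H^{1/2}_x$ gives a global solution for every Knudsen number $\varepsilon>0$. This is a kinetic counterpart of the Fujita--Kato theorem \cite{FK}.

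We next compare with earlier work. The perturbative theory goes back to Ukai \cite{U74}; see \cite{Guo04,LYY} for the energy method and \cite{UY,Guo10,DHWY} for bounded solutions. The approach of \cite{DLX} was extended to non-cutoff kernels in \cite{MS}, to soft potentials in \cite{DS}, and to homogeneous spaces in \cite{LSX}. The Wiener algebra was used in \cite{DLSS}. In all of these works the data are bounded in $x$.

Below that level, T.~Chen, Denlinger and Pavlovi\'c \cite{CDP19} proved local well-posedness for $s>1$. X.~Chen and Holmer \cite{CH} discovered that uniform continuity of the solution map fails for $s<1$; see \cite{CGSZ} for hard spheres. The work closest to ours is \cite{CSZ26}. For hard spheres near a Maxwellian, it proves global well-posedness in $L^2_\xi H^s_x$ for $s>1$, and failure of uniform continuity for $0\leq s<1$. Theorem \ref{besov} supplies the Besov endpoint $s=1$, for all $0\leq\ga\leq1$. Theorems \ref{main} and \ref{sharp} show that the threshold for global solvability with small nonnegative data is $s=1/2$. There is no conflict with \cite{CSZ26}, because Theorem \ref{main} asserts neither uniform continuity nor persistence of $H^s_x$ regularity. We also stress that what breaks down in Theorem \ref{sharp} is the velocity decay $\mu^{-1/2}F\in L^2_\xi$, on which the perturbation framework rests. The density $F$ itself stays bounded. For growth of such weighted norms as $t\to\infty$ in the homogeneous equation, see \cite{LPY}.

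Near vacuum, smallness in scaling-critical norms has been exploited in \cite{Ars,CDP21,HJ,CSZ23,HJKL}. In particular, He, Jiang, Kuo and Liang \cite{HJKL} treat $0\leq\ga\leq1$ for data that are small in weighted $L^3_{x,\xi}$ and belong to weighted $L^{15/8}_{x,\xi}$. We borrow two ideas from these papers. One is to dominate the solution by means of the gain term, following Kaniel and Shinbrot \cite{KS}, and to control the gain term by Strichartz estimates. The other, from \cite{HJ}, is to treat the loss term at a lower Lebesgue exponent. The proof of Theorem \ref{besov} shares with \cite{CSZ26} the plan of estimating $\nu^{-1/2}\Ga$ in $L^2_t$ by dispersion. It uses the transversality of characteristics; see \cite{HLPZ,Nie} for related endpoint Besov results near vacuum.

The proof of Theorem \ref{main} has three main steps. First, the Maxwellian factor in the gain term yields decay in $\xi$. This allows the Strichartz estimates to close in $X$ with no additional weight (Lemma \ref{l.gain}).

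Second, near equilibrium the gain-only majorant grows exponentially, so the damping must be recovered. The collision frequency of $F$ may vanish, since $f$ is not small pointwise. We show that its integral along characteristics nevertheless grows linearly (Lemma \ref{l.damp}), because the negative part of $f$ obeys a linear inequality. For bounded solutions, a lower bound on this frequency was used in \cite{DW}.

Third, the compact part of $L$ is not small. Velocity averaging \cite{GLPS} reduces it to finitely many moments at bounded frequencies (Lemma \ref{l.av}), in the spirit of the $L^2$--$L^\infty$ method \cite{UY,Guo10}. These moments behave like solutions of the Navier--Stokes equations (Lemma \ref{l.low}), and Kato's time weights \cite{Kato} close the estimate.

Section \ref{s.not} fixes the notation. Sections \ref{s.bil} and \ref{s.non} treat the collision term, and Section \ref{s.damp} treats the damping and the moments. The a priori estimate, the local theory and the proof of Theorem \ref{main} occupy Sections \ref{s.apr}--\ref{s.glob}. Theorems \ref{sharp} and \ref{besov} are proved in Sections \ref{s.sharp} and \ref{s.besov}. The known linear estimates that we use are stated in the appendix.

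\section{Notations and function spaces}\label{s.not}

The letters $C$ and $c$ denote positive constants that may change from line to line. We write $A\lesssim B$ for $A\leq CB$, and $A\sim B$ when both $A\lesssim B$ and $B\lesssim A$. We put $\lr\xi=(1+|\xi|^2)^{1/2}$ and $f_\pm=\max\{\pm f,0\}$. The inner product of $L^2_\xi$ is $(\cdot,\cdot)$.

Let $\De_q$, $q\geq-1$, be the nonhomogeneous dyadic blocks in $x$, and let $S_q=\chi(2^{-q}D)$, $q\geq0$, be the low frequency cut-offs; see \cite{BCD}. Here $\chi=1$ for $|k|\leq3/4$ and $\chi=0$ for $|k|\geq4/3$. As in \cite{DLX}, $B^s_x=B^s_{2,1}$ and
$$
\|f\|_{\widetilde L^2_\xi(B^s_x)}=\sum_{q\geq-1}2^{qs}\|\De_qf\|_{L^2_{x,\xi}},\qquad
\|f\|_{\widetilde L^\varrho_T\widetilde L^2_\xi(B^s_x)}=\sum_{q\geq-1}2^{qs}\|\De_qf\|_{L^\varrho(0,T;L^2_{x,\xi})}.
$$

Set $X_p=L^2(\R^3_\xi;L^p(\R^3_x))$, so that $X=X_3$ and $Y=X_3+X_4$. Sums of spaces carry the usual infimum norm. All these norms are monotone in $|g|$, and $\|g\|_Y\leq\|g\|_X$. Splitting $g\in X_p$ according to whether $|g|$ exceeds $\|g(\cdot,\xi)\|_{L^p_x}$ gives the continuous embedding
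\begin{equation}\label{split}
X_p\subset X_{p_0}+X_{p_1},\qquad 1\leq p_0\leq p\leq p_1\leq\infty .
\end{equation}

The transport group $U(t)g=g(x-t\xi,\xi)$ is isometric on each of these spaces. For $f=f(t,x,\xi)$ and an interval $I$, put
$$
f^\#(t)=U(-t)f(t),\qquad M_If=\sup_{t\in I}|f^\#(t)|,\qquad
\|f\|_{Z_I}=\|f\|_{L^4(I\times\R^3_x;L^{12/7}_\xi)} .
$$
Then $|f(t)|\leq U(t)M_If$ for $t\in I$.

\begin{definition}
The space $\CX_T$ consists of the measurable functions $f$ such that $f^\#(\cdot,x,\xi)$ is continuous on $[0,T]$ for a.e.\ $(x,\xi)$ and
$$
\|f\|_{\CX_T}:=\|M_{[0,T]}f\|_X<\infty .
$$
A \emph{strong solution} of \eqref{eq} on $[0,T]$ is a function $f\in\CX_T$ such that, for a.e.\ $(x,\xi)$,
$$
f^\#(t)=f_0+\int_0^t\{-Lf+\Ga(f,f)\}^\#(s)\,ds,\qquad 0\leq t\leq T .
$$
It is \emph{global} if this holds for every $T$. A function $f$ is \emph{admissible} if $f\geq-\mu^{1/2}$.
\end{definition}

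By dominated convergence, $\CX_T\subset C([0,T];X)$. By \eqref{R} and \eqref{holder} below, all the collision terms are locally integrable for $f\in\CX_T$. They are therefore integrable along almost every characteristic. Strong solutions are not required to be admissible.

\section{Bilinear estimates}\label{s.bil}

Write $\Ga(g,h)=\Ga_{gain}(g,h)-h\,\CR g$, where
\begin{align*}
\Ga_{gain}(g,h)&=\int|\xi-\xi_*|^\ga B_0(\theta)\mu^{1/2}(\xi_*)g(\xi_*')h(\xi')\,d\xi_*d\om,\\
\CR g&=\int|\xi-\xi_*|^\ga B_0(\theta)\mu^{1/2}(\xi_*)g(\xi_*)\,d\xi_*d\om .
\end{align*}
Then $L=\nu-K$ and $K=K_2-K_1$, with
$$
\nu=\CR\mu^{1/2},\quad K_1g=\mu^{1/2}\CR g,\quad
K_2g=\Ga_{gain}(\mu^{1/2},g)+\Ga_{gain}(g,\mu^{1/2}).
$$
We put $\CK=K_1+K_2$ and $\nu_0=\inf\nu>0$. It is standard that $\nu\sim\lr\xi^\ga$, that $\FP\Ga(g,g)=0$, and that
\begin{equation}\label{coer}
(Lg,g)\geq c\|\nu^{1/2}\{\FI-\FP\}g\|^2_{L^2_\xi}.
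\end{equation}
We shall mostly use \eqref{eq} in the form
\begin{equation}\label{eq2}
(\pa_t+\xi\cdot\na_x+\nu+\CR f)f=Kf+\Ga_{gain}(f,f).
\end{equation}
Observe that
\begin{equation}\label{R}
|\CR g|\lesssim\nu\,(|g|,\mu^{1/4}),\qquad\text{and}\qquad \nu+\CR g\geq0\ \text{ if $g$ is admissible}.
\end{equation}
Moreover $|\Ga_{gain}(g,h)|\lesssim\CG(|g|,|h|)$, where
$$
\CG(g,h)=\int\lr{\xi-\xi_*}\,|\cos\theta|\,\mu^{1/4}(\xi_*)g(\xi_*')h(\xi')\,d\xi_*d\om .
$$
Under the probability measure $(2\pi)^{-1}|\cos\theta|d\om$, the points $\xi'$ and $\xi_*'$ are antipodal and uniformly distributed on the sphere with diameter $[\xi,\xi_*]$. In particular $\CG(g,h)=\CG(h,g)$.

The following inequalities are of the convolution type studied in \cite{ACG,HJKL}. What matters here is the positive power of $\lr\xi$ on the left of \eqref{G2}.

\begin{lemma}\label{l.G}
With all norms taken in $\xi$,
\begin{align}
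\|\CG(g,h)\|_{L^2}&\lesssim\|g\|_{L^2}\|h\|_{L^2},\label{G1}\\
\|\lr\xi^{7/12}\CG(g,h)\|_{L^6}&\lesssim\|g\|_{L^{12/7}}\|h\|_{L^{12/7}},\label{G2}\\
\|\CG(g,h)\|_{L^{12/7}}&\lesssim\|g\|_{L^{12/7}}\|h\|_{L^{6/5}}.\label{G3}
\end{align}
\end{lemma}

\begin{proof}
We may assume $g,h\geq0$. We prove \eqref{G1} together with the endpoint bounds
\begin{align}
\|\lr\xi\CG(g,h)\|_{L^1}&\lesssim\|g\|_{L^1}\|h\|_{L^1},\label{Ga}\\
\|\lr\xi^{1/2}\CG(g,h)\|_{L^\infty}&\lesssim\|g\|_{L^2}\|h\|_{L^2},\label{Gb}\\
\|\lr\xi^{-2}\CG(g,h)\|_{L^{3/2}}&\lesssim\|g\|_{L^\infty}\|h\|_{L^1}.\label{Gc}
\end{align}
These imply the other two claims by bilinear complex interpolation with weights. Indeed, \eqref{Ga} and \eqref{Gb} in the proportions $(\frac16,\frac56)$ give \eqref{G2}. The bounds \eqref{Ga}, \eqref{Gb}, \eqref{Gc} in the proportions $(\frac5{12},\frac13,\frac14)$ give \eqref{G3}, with a spare factor $\lr\xi^{1/12}$ on the left.

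\medskip
\noindent\underline{\it Proof of \eqref{G1} and \eqref{Ga}.}
Let $\Pi$ denote the average with respect to $(2\pi)^{-1}|\cos\theta|d\om$. The collisional change of variables gives
$$
\int\CG(g,h)\phi\,d\xi=2\pi\iint\lr{\xi-\xi_*}\,g(\xi_*)h(\xi)\,\Pi[\mu^{1/4}(\xi_*')\phi(\xi')]\,d\xi d\xi_* .
$$
The part of any sphere that lies in a unit ball has bounded area. Hence
$$
\Pi[\mu^{1/8}(\xi_*')]\lesssim\lr{\xi-\xi_*}^{-2}.
$$
Taking $\phi=\lr\xi$ and using $\lr{\xi'}\lesssim\lr{\xi_*'}\lr{\xi-\xi_*}$, we get \eqref{Ga}. For $\phi\in L^2$, the Cauchy--Schwarz inequality gives
$$
\lr{\xi-\xi_*}^2\,\big|\Pi[\mu^{1/4}(\xi_*')\phi(\xi')]\big|^2\lesssim\Pi[\mu^{1/4}(\xi_*')|\phi(\xi')|^2].
$$
The integral of the right side in $(\xi,\xi_*)$ is $C\|\phi\|_{L^2}^2$, and \eqref{G1} follows by duality.

\medskip
\noindent\underline{\it Proof of \eqref{Gb}.}
Put $y=\xi'-\xi$ and $z=\xi_*'-\xi$, so that $y\perp z$ and $\xi_*=\xi+y+z$. Carleman's representation reads
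\begin{equation}\label{carl}
\CG(g,h)(\xi)=2\int\frac{\lr{y+z}}{|y+z|}\,\mu^{1/4}(\xi+y+z)\,g(\xi+z)h(\xi+y)\,dm,
\end{equation}
where $dm=\de(y\cdot z)\,dydz$, that is,
$$
\int\Phi\,dm=\int_{\R^3}\frac{dy}{|y|}\int_{y^\perp}\Phi\,dz=\int_{\R^3}\frac{dz}{|z|}\int_{z^\perp}\Phi\,dy .
$$
Uniformly in $v\in\R^3$ and in the plane $P$ through the origin,
\begin{equation}\label{plane}
\int_P(1+|y|^{-1})\,\mu^{1/8}(v+y)\,dy\lesssim1 .
\end{equation}
By symmetry it suffices to treat the region $|y|\leq|z|$, where $|y+z|\sim|z|$. There, $\lr\xi^{1/2}$ times the kernel in \eqref{carl} is at most $C\lr z^{3/2}|z|^{-1}w$, with $w=\mu^{1/8}(\xi+y+z)$.

By the Cauchy--Schwarz inequality and \eqref{plane}, the square of the contribution of $|z|\geq1$ is bounded by a constant times
$$
\int|y|\,w\,h(\xi+y)^2\,dm\ \int\frac{|z|}{|y|}\,w\,g(\xi+z)^2\,dm\lesssim\|h\|_{L^2}^2\|g\|_{L^2}^2 .
$$
The square of the contribution of $|z|\leq1$ is bounded by a constant times
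$$
\int_{|y|\leq|z|}\frac{|y|^{3/2}}{|z|^{5/2}}\,h(\xi+y)^2\,dm\ \int_{|y|\leq|z|}\frac{|z|^{1/2}}{|y|^{3/2}}\,g(\xi+z)^2\,dm=(4\pi)^2\|h\|_{L^2}^2\|g\|_{L^2}^2 .
$$

\medskip
\noindent\underline{\it Proof of \eqref{Gc}.}
By \eqref{carl} and \eqref{plane},
$$
\CG(g,h)(\xi)\lesssim\|g\|_{L^\infty}\int|\xi-v|^{-1}h(v)\,dv.
$$
Since $\sup_v\int\lr\xi^{-3}|\xi-v|^{-3/2}d\xi<\infty$, Minkowski's inequality gives \eqref{Gc}.
\end{proof}

\section{Estimate on nonlinear term}\label{s.non}

Let $1/p=1/p_1+1/p_2\leq1$. By \eqref{G1}, \eqref{R}, and the inequalities of Minkowski and H\"older in $x$,
\begin{equation}\label{holder}
\|\CG(g,h)\|_{X_p}+\|\nu^{-1}h\,\CR g\|_{X_p}\lesssim\|g\|_{X_{p_1}}\|h\|_{X_{p_2}} .
\end{equation}
Together with \eqref{split}, this gives
\begin{equation}\label{GaY}
\|\nu^{-1}\Ga(g,g)\|_{X_{3/2}+X_2}\lesssim\|g\|_Y^2 .
\end{equation}
For the gain term, integration along characteristics restores the integrability lost in \eqref{holder}.

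\begin{lemma}\label{l.gain}
Let $I$ be an interval of length at most one. Then
\begin{align}
\|f\|_{Z_I}&\lesssim\|M_If\|_X,\label{ZX}\\
\Big\|\int_I\CG(|f|,|g|)^\#dt\Big\|_X&\lesssim\|f\|_{Z_I}\|g\|_{Z_I},\label{gainZ}\\
\Big\|\int_I\CG(|f|,|g|)^\#dt\Big\|_X&\lesssim\|M_If\|_X\|M_Ig\|_Y.\label{gainY}
\end{align}
\end{lemma}

\begin{proof}
Let $G=M_If$ and $m(\xi)=\|G(\cdot,\xi)\|_{L^3_x}$. Write $G=m^{1/3}G_1$, with $G_1=0$ where $m=0$. Then
$$
\|m^{1/3}\|_{L^6_\xi}=\|G\|_X^{1/3},\qquad\|G_1\|_{L^3_{x,\xi}}=\|G\|_X^{2/3}.
$$
Since $|f(t)|\leq m^{1/3}U(t)G_1$ and $\frac7{12}=\frac16+\frac5{12}$, estimate \eqref{ZX} follows from H\"older's inequality and \eqref{str} with $a=3$.

Next, $\lr\xi^{-7/12}\in L^6_\xi$, so $\|h\|_X\lesssim\|\lr\xi^{7/12}h\|_{L^3_{x,\xi}}$. By \eqref{str.d}, the left side of \eqref{gainZ} is therefore at most
$$
C\|\lr\xi^{7/12}\CG(|f|,|g|)\|_{L^2(I\times\R^3;L^6_\xi)}.
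$$
Now \eqref{G2} and H\"older's inequality give \eqref{gainZ}.

Finally, by \eqref{split} we have $M_Ig\leq g_1+g_2$ with $g_i\geq0$ and $\|g_1\|_{X}+\|g_2\|_{X_\infty}\lesssim\|M_Ig\|_Y$. We estimate the contribution of $U(t)g_1$ by \eqref{gainZ} and \eqref{ZX}, and that of $U(t)g_2$ by \eqref{holder}. This proves \eqref{gainY}.
\end{proof}

In the equation for a difference of solutions, part of the loss term has no sign. We therefore measure differences in a weaker norm. Put
$$
W(x,\xi)=\lr\xi^{-1}(1+|x|^2+|\xi|^2)^{-1},\qquad
d_T(f,\tilde f)=\|W\,M_{[0,T]}(f-\tilde f)\|_{L^{3/2}_{x,\xi}} .
$$
Since $W\in L^6_\xi L^3_x$, we have $\|Wg\|_{L^{3/2}_{x,\xi}}\lesssim\|g\|_X$, so $d_T$ is finite on $\CX_T$. Consider the linear equation
\begin{equation}\label{lin}
(\pa_t+\xi\cdot\na_x+\nu+\CR g)f=Kg+\Ga_{gain}(g,g)
\end{equation}
and the condition
\begin{equation}\label{H}
\int_s^t(\nu+\CR g)^\#d\tau\geq-1\quad\text{for all }0\leq s\leq t\leq T\text{ and a.e. }(x,\xi).
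\end{equation}
By \eqref{R}, every admissible $g$ satisfies \eqref{H}.

\begin{lemma}\label{l.diff}
Let $I=[0,T]$ with $T\leq1$. Let $(f,g)$ and $(\tilde f,\tilde g)$ be pairs of functions in $\CX_T$ that satisfy \eqref{lin} along almost every characteristic. If $g$ satisfies \eqref{H}, then
$$
d_T(f,\tilde f)\lesssim\|f(0)-\tilde f(0)\|_X+\big(T+\|g\|_{Z_I}+\|\tilde g\|_{Z_I}+\|\tilde f\|_{Z_I}\big)\,d_T(g,\tilde g).
$$
\end{lemma}

\begin{proof}
Let $h=g-\tilde g$. Then
\begin{gather*}
(\pa_t+\xi\cdot\na_x+\nu+\CR g)(f-\tilde f)=Kh+J,\\
J=\Ga_{gain}(h,g)+\Ga_{gain}(\tilde g,h)-\tilde f\,\CR h .
\end{gather*}
For $|t|\leq1$ we have $U(t)W\sim W$. Thus \eqref{H} implies
\begin{equation}\label{diff1}
W\,M_I(f-\tilde f)\lesssim W|f(0)-\tilde f(0)|+\int_I\big(W|Kh|+W|J|\big)^\#dt .
\end{equation}
For the same reason, $w=W|h|$ satisfies $w(t)\lesssim U(t)(WM_Ih)$. By \eqref{str} with $a=3/2$,
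\begin{equation}\label{diff2}
\|w\|_{L^\infty(I;L^{3/2}_{x,\xi})}+\|w\|_{L^2(I\times\R^3;L^{6/5}_\xi)}\lesssim d_T(g,\tilde g).
\end{equation}

Since $W(x,\xi)\lesssim\lr{\xi-v}^3W(x,v)$, Lemma \ref{a.K} and Young's inequality give $\|WKh\|_{L^{3/2}_{x,\xi}}\lesssim\|w\|_{L^{3/2}_{x,\xi}}$. Next, conservation of energy gives
$$
W(x,\xi)\leq\lr{\xi_*}^3\min\{W(x,\xi'),W(x,\xi_*')\},
$$
and we also have $\lr\xi W(x,\xi)\leq\lr{\xi_*}^3W(x,\xi_*)$. The factor $\lr{\xi_*}^3$ is absorbed by the Maxwellian, so
$$
W|J|\lesssim\CG(|g|+|\tilde g|,w)+|\tilde f|\,\|w\|_{L^{6/5}_\xi}.
$$
By \eqref{G3}, \eqref{diff2} and H\"older's inequality,
$$
\|WJ\|_{L^{4/3}(I\times\R^3;L^{12/7}_\xi)}\lesssim\big(\|g\|_{Z_I}+\|\tilde g\|_{Z_I}+\|\tilde f\|_{Z_I}\big)\,d_T(g,\tilde g).
$$
It remains to take the $L^{3/2}_{x,\xi}$ norm of \eqref{diff1} and to use the second bound in \eqref{str.d}.
\end{proof}

\section{Estimate on damping and velocity moments}\label{s.damp}

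In this section and the next, $f$ is an admissible strong solution on $[0,N]$, where $N\geq1$ is an integer. For $0\leq n<N$ we set
$$
I_n=[n,n+1],\qquad A_n=\|M_{I_n}f\|_X,\qquad D_n=\|M_{I_n}f\|_Y\leq A_n .
$$
All constants are independent of $f$, $n$ and $N$.

\begin{lemma}\label{l.damp}
If $\de=\max_nA_n$ is small enough, then for a.e.\ $(x,\xi)$,
$$
\int_s^t(\nu+\CR f)^\#d\tau\geq\frac{\nu_0}2(t-s)-C,\qquad0\leq s\leq t\leq N .
$$
\end{lemma}

\begin{proof}
Since $0\leq f_-\leq\mu^{1/2}$, we have
$$
-\Ga_{gain}(f,f)\leq\Ga_{gain}(f_+,f_-)+\Ga_{gain}(f_-,f_+)\leq K_2|f|,\qquad f_-|\CR f|\leq K_1|f| .
$$
Multiplying \eqref{eq2} by $-\mathbf 1_{f<0}$ therefore gives
$$
(\pa_t+\xi\cdot\na_x+\nu)f_-\leq2\CK|f| .
$$
By Lemma \ref{a.K}, $\CK|f|\lesssim m(t,x):=\|f(t,x,\cdot)\|_{L^{12/7}_\xi}$. Hence
$$
f_-(t,x,\xi)\lesssim e^{-\nu_0t}+\int_0^te^{-\nu_0\tau}m(t-\tau,x-\tau\xi)\,d\tau .
$$
We integrate against $\mu^{1/4}$ and use H\"older's inequality in $\xi$. For the function $\beta(t)=\|(f_-(t),\mu^{1/4})\|_{L^\infty_x}$ this yields
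$$
\beta(t)\lesssim e^{-\nu_0t}+\int_0^te^{-\nu_0\tau}\tau^{-3/4}\|m(t-\tau)\|_{L^4_x}\,d\tau .
$$
By \eqref{ZX}, $\int_{I_n}\|m\|_{L^4_x}dt\lesssim\de$ for each $n$. Consequently
$$
\int_s^t\beta\,d\tau\leq C+C\de\,(t-s+1).
$$
By \eqref{R}, we have $\nu+\CR f\geq\nu\,(1-C\beta)_+\geq\nu_0(1-C\beta)$ almost everywhere. The lemma follows by integration along characteristics.
\end{proof}

From now on $E$ stands for either $X$ or $Y$. Correspondingly, $E_x$ stands for $L^3_x$ or $L^3_x+L^4_x$.

\begin{lemma}\label{l.av}
For each $\eta>0$ there are $q\geq0$, $C_\eta>0$ and finitely many bounded, compactly supported functions $e_j(\xi)$ such that
$$
\int_{I_n}\|Kf\|_E\,dt\leq\eta\|M_{I_n}f\|_E+C_\eta D_n^2+C_\eta\sum_j\sup_{t\in I_n}\|S_q(f(t),e_j)\|_{E_x}.
$$
\end{lemma}

\begin{proof}
By \eqref{finite}, it is enough to prove the following claim. Let $e$ be bounded with compact support, let $\rho=(f,e)$, and let $\kappa>0$. Then for all large $q$,
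\begin{equation}\label{av1}
\|(1-S_q)\rho\|_{L^1(I_n;E_x)}\leq\kappa\|M_{I_n}f\|_E+C_{\kappa,e}D_n^2 .
\end{equation}
The constants below may depend on $e$. On $I_n$ we write $\rho=\rho_1+\rho_2$, where
\begin{align*}
\rho_1(t)&=\big(U(t)f^\#(n),e\big)-\int_n^t\big(U(t)(Lf)^\#(s),e\big)\,ds,\\
\rho_2(t)&=\int_n^t\big(U(t-s)\Ga(f,f)(s),e\big)\,ds .
\end{align*}
Only velocities in the support of $e$ occur, and $\|\mathbf 1_{\operatorname{supp}e}Lg\|_E\lesssim\|g\|_E$. Lemma \ref{a.av} with $p=3,4$ therefore gives
\begin{equation}\label{av2}
\|(1-S_q)\rho_1\|_{L^1(I_n;E_x)}\lesssim2^{-q/4}\|M_{I_n}f\|_E .
\end{equation}

Next we have
$$
\|(U(t)|g|,|e|)\|_{L^4(I_n\times\R^3)}\lesssim\|g\|_Y.
$$
For $g\in X_3$ this follows from \eqref{ZX}, and for $g\in X_4$ from Minkowski's inequality. It applies both to $\rho$ and to $\rho_1$, and so it controls $\rho_2=\rho-\rho_1$. Using also \eqref{GaY}, we obtain
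$$
\|\rho_2\|_{L^4(I_n\times\R^3)}\lesssim D_n,\qquad\sup_{t\in I_n}\|\rho_2(t)\|_{L^{3/2}_x+L^2_x}\lesssim D_n^2 .
$$
For any $\kappa'>0$ one has $\|u\|_{L^3}\leq\kappa'\|u\|_{L^4}+C_{\kappa'}\|u\|_{L^{3/2}+L^2}$. To see this, split $u$ into an $L^{3/2}$ part and an $L^2$ part, each dominated by $|u|$, and interpolate each with $L^4$. Thus
$$
\|(1-S_q)\rho_2\|_{L^1(I_n;L^3_x)}\lesssim\kappa'D_n+C_{\kappa'}D_n^2,
$$
uniformly in $q$. Since $D_n\leq\|M_{I_n}f\|_E$, this and \eqref{av2} prove \eqref{av1}.
\end{proof}

At bounded frequencies we use the full linearized operator and the cancellation $\FP\Ga(f,f)=0$.

\begin{lemma}\label{l.low}
Fix $q\geq0$ and a bounded, compactly supported $e(\xi)$. Let $(p,\sigma)$ be $(3,\frac12)$ or $(4,\frac34)$. Then, with constants depending on $q$ and $e$,
$$
\|S_q(f(t),e)\|_{L^p_x}\lesssim(1+t)^{\frac14-\frac\sigma2}\ell(t)+\Big(\int_0^t(t-s)^{-\sigma}\|f(s)\|_Y^4\,ds\Big)^{1/2},
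$$
where
$$
\ell(t)^2=\int\min\{|k|,1\}\,e^{-c|k|^2t}|\hat f_0|^2\,dkd\xi .
$$
In particular, if $\|f_0\|_*<\infty$, then $\ell(t)\leq\|f_0\|_*$ and $\ell(t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\nu X_r$ be the space with norm $\|\nu^{-1}g\|_{X_r}$, where $1\leq r<\infty$. By Lemma \ref{a.K}, $K$ is bounded on it. Hence $B=-\xi\cdot\na_x-L$ generates a semigroup on $\nu X_r$, as a bounded perturbation of $e^{-\nu t}U(t)$. These semigroups agree for different $r$ and commute with convolutions in $x$. For $r=2$, $e^{tB}$ is the Fourier multiplier $e^{tB(k)}$ with $B(k)=-ik\cdot\xi-L$. Gronwall's inequality in $\nu X_{3/2}+\nu X_3$ shows that $f$ is given by Duhamel's formula. Therefore
\begin{equation}\label{duh}
S_qf(t)=e^{tB}S_qf_0+\int_0^te^{(t-s)B}h(s)\,ds,\qquad h=S_q\Ga(f,f).
\end{equation}
Here $\FP h=0$. By \eqref{GaY} and Bernstein's inequality,
\begin{equation}\label{hY}
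\|\nu^{-1}h(s)\|_{L^2_{x,\xi}}\lesssim\|f(s)\|_Y^2 .
\end{equation}
Only frequencies $|k|\leq2^{q+1}$ occur. By Lemma \ref{a.lin} we can fix $c>0$ such that, for these $k$,
\begin{equation}\label{decay}
\|e^{tB(k)}\|_{L^2_\xi\to L^2_\xi}\lesssim e^{-c|k|^2t},\qquad c|k|^2\leq\nu_0 .
\end{equation}

We use the embedding $\dot H^\sigma\subset L^p$ for both terms in \eqref{duh}. For the first term, \eqref{decay} and
$$
|k|^{2\sigma}e^{-c|k|^2t}\lesssim(1+t)^{\frac12-\sigma}\min\{|k|,1\},\qquad|k|\leq2^{q+1},
$$
give the asserted bound when $S_qf_0\in X_2$. In general we apply this to the functions $(1-\chi(2^jD))S_qf_0\in X_2$, which converge to $S_qf_0$ in $X$ as $j\to\infty$.

For the second term, put
$$
\phi(t)=e^{tB(k)^*}e=e^{tB(-k)}e,\qquad\psi=\{\FI-\FP\}\phi,
$$
and write $\|\cdot\|$ for the $L^2_\xi$ norm. By \eqref{coer}, $\|\psi\|^2\leq-C\frac d{dt}\|\phi\|^2$. We multiply by $e^{c|k|^2t}$, integrate by parts and use \eqref{decay}, to get
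$$
\int_0^\infty e^{c|k|^2t}\big(\|\psi\|^2+|k|^2\|\phi\|^2\big)\,dt\lesssim1 .
$$
Moreover,
$$
(\pa_t-ik\cdot\xi+\nu)\psi=K\psi+ik\cdot\xi\,\FP\phi-\FP(ik\cdot\xi\,\phi),
$$
and $\nu K$ is bounded on $L^2_\xi$. Thus
$$
\|\nu\psi(t)\|\lesssim e^{-\nu_0t}+\int_0^te^{-\nu_0(t-s)}\big(\|\psi(s)\|+|k|\,\|\phi(s)\|\big)\,ds .
$$
Since $c|k|^2\leq\nu_0$, Young's inequality gives $\int_0^\infty e^{c|k|^2t}\|\nu\psi\|^2dt\lesssim1$. Because $\FP h=0$, it follows that
\begin{align*}
\Big|\int_0^t\big(e^{(t-s)B(k)}\hat h(s),e\big)\,ds\Big|^2&=\Big|\int_0^t\big(\hat h(s),\psi(t-s)\big)\,ds\Big|^2\\
&\lesssim\int_0^te^{-c|k|^2(t-s)}\|\nu^{-1}\hat h(s)\|^2\,ds .
\end{align*}
Multiply by $|k|^{2\sigma}$ and use $|k|^{2\sigma}e^{-c|k|^2\tau}\lesssim\tau^{-\sigma}$. Integration in $k$ and \eqref{hY} complete the proof.
\end{proof}

\section{Global a priori estimate}\label{s.apr}

Put $\widetilde D_n=(1+n)^{1/8}D_n$ and $\CA_N=\max_{0\leq n<N}(A_n+\widetilde D_n)$.

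\begin{lemma}\label{l.apr}
There are $\de_1>0$ and $C_1\geq1$ such that, if $\|f_0\|_*<\infty$ and $\CA_N\leq\de_1$, then
\begin{equation}\label{apr}
\CA_N\leq C_1\|f_0\|_* .
\end{equation}
If these hypotheses hold for every $N$, then $A_n\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq2} and Lemma \ref{l.damp},
$$
M_{I_n}f\lesssim e^{-\nu_0n/2}|f_0|+\sum_{m=0}^ne^{-\nu_0(n-m)/2}\int_{I_m}\big(|Kf|+\CG(|f|,|f|)\big)^\#dt .
$$
Let $(E,\sigma,u_n)$ be either $(X,\frac12,A_n)$ or $(Y,\frac34,\widetilde D_n)$. In both cases
$$
u_n=(1+n)^{\frac\sigma2-\frac14}\|M_{I_n}f\|_E .
$$
We take the $E$ norm above, and apply \eqref{gainY} and Lemmas \ref{l.av} and \ref{l.low}. Since $1+n\leq(1+m)(1+n-m)$ and $D_m\leq A_m$, we get
\begin{equation}\label{rec}
u_n\leq Ce^{-\nu_0n/4}\|f_0\|_X+C\sum_{m=0}^ne^{-\nu_0(n-m)/4}\big\{\eta u_m+C_\eta A_m\widetilde D_m+C_\eta\Lambda_m\big\},
\end{equation}
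where $C$ does not depend on $\eta$, and
$$
\Lambda_m=\sup_{t\in I_m}\Big\{\ell(t)+\Big((1+t)^{\sigma-\frac12}\int_0^t(t-s)^{-\sigma}\|f(s)\|_Y^4\,ds\Big)^{1/2}\Big\}.
$$
Fix $\eta$ so that $C\eta\sum_{j\geq0}e^{-\nu_0j/4}\leq1/2$. This also fixes $q$ and the $e_j$. We have $\|f(s)\|_Y\lesssim\CA_N(1+s)^{-1/8}$ and
\begin{equation}\label{beta}
\int_0^t(t-s)^{-\sigma}(1+s)^{-1/2}\,ds\lesssim(1+t)^{\frac12-\sigma}.
\end{equation}
Hence $\Lambda_m\lesssim\|f_0\|_*+\CA_N^2$. Taking the maximum over $n<N$ in \eqref{rec}, for both choices of $E$, we find
$$
\CA_N\lesssim\|f_0\|_*+\CA_N^2 .
$$
This proves \eqref{apr} if $\de_1$ is small.

For the last assertion, let $d=\limsup\widetilde D_n\leq\de_1$. Any fixed bounded range of $s$ contributes $O(m^{-1/4})$ to $\Lambda_m$. Since $\ell(t)\to0$, \eqref{beta} gives $\limsup\Lambda_m\lesssim d^2$. By \eqref{rec}, $\limsup u_n\lesssim\de_1d$. The choice $E=Y$ gives $d=0$ if $\de_1$ is small. The choice $E=X$ then gives $A_n\to0$.
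\end{proof}

\section{Local existence}\label{s.loc}

The local theory needs neither smallness nor the Fourier term in $\|\cdot\|_*$.

\begin{theorem}\label{local}
There are $\de_0,\de_2>0$ and $C_2\geq1$ such that the following hold.

\noindent{\rm(i)} Let $f_0\in X$ be admissible, and let $T\in(0,1]$ be so small that
\begin{equation}\label{T}
T(1+\|f_0\|_X)+\|U(t)f_0\|_{Z_{[0,T]}}<\de_0 .
\end{equation}
Then \eqref{eq} has an admissible strong solution on $[0,T]$, with $\|f\|_{\CX_T}\leq2\|f_0\|_X$. On the set of admissible data satisfying \eqref{T}, the map $f_0\mapsto f$ is continuous from $X$ to $\CX_T$.

\noindent{\rm(ii)} On any interval $[0,T]$, two strong solutions with the same data coincide, provided that one of them satisfies \eqref{H}. This is the case if one of them is admissible.

\noindent{\rm(iii)} If $f_0$ is admissible and $\|f_0\|_X\leq\de_2$, then the solution exists on $[0,1]$, and $\|M_{[0,1]}f\|_E\leq C_2\|f_0\|_E$ for $E=X,Y$.
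\end{theorem}

\begin{proof}
Write $I=[0,T]$.

\medskip
\noindent\underline{\it A majorant.}
For $G\in X$ define
$$
\Psi(G)=\int_0^TU(-t)\big\{\CK U(t)G+\Ga_{gain}(U(t)G,U(t)G)\big\}\,dt .
$$
By Lemma \ref{l.gain},
\begin{align*}
\|\Psi(G)\|_X&\lesssim T\|G\|_X+\|UG\|_{Z_I}^2,\\
\|\Psi(G)-\Psi(G')\|_X&\lesssim\big(T+\|UG\|_{Z_I}+\|UG'\|_{Z_I}\big)\|G-G'\|_X .
\end{align*}
Consider the set of $G\geq0$ with $\|G-|f_0|\|_X\leq\de_0^{1/2}$. On it, $\|UG\|_{Z_I}\lesssim\de_0^{1/2}$ and $\|\Psi(G)\|_X\lesssim\de_0$. For small $\de_0$, the map $G\mapsto|f_0|+\Psi(G)$ is thus a contraction of this set. Call its fixed point $G=G[f_0]$. The second inequality above also gives
\begin{equation}\label{maj}
\|G[f_0]\|_X\leq2\|f_0\|_X,\qquad\|G[f_0]-G[\tilde f_0]\|_X\leq2\|f_0-\tilde f_0\|_X
\end{equation}
for data satisfying \eqref{T}.

\medskip
\noindent\underline{\it Existence.}
Let $\CB$ be the set of admissible $g\in\CX_T$ with $M_Ig\leq G$. It contains $0$. It is complete for $d_T$, because a Cauchy sequence has a subsequence that converges uniformly on almost every characteristic.

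For $g\in\CB$, let $f=\Phi g$ solve \eqref{lin} with $f(0)=f_0$. Since $\nu+\CR g\geq0$, we have $M_If\leq|f_0|+\Psi(G)=G$. Equation \eqref{lin} is equivalent to
\begin{equation}\label{pos}
(\pa_t+\xi\cdot\na_x+\nu+\CR g)(\mu^{1/2}+f)=\Ga_{gain}(\mu^{1/2}+g,\mu^{1/2}+g),
\end{equation}
so $f$ is admissible. Hence $\Phi$ maps $\CB$ into itself. By Lemma \ref{l.diff},
$$
d_T(\Phi g,\Phi\tilde g)\lesssim\de_0^{1/2}d_T(g,\tilde g).
$$
For small $\de_0$, the map $\Phi$ therefore has a fixed point, which is the required solution.

\medskip
\noindent\underline{\it Continuity.}
Let $f_0^j\to f_0$ in $X$, and denote the solutions and majorants by $f^j$ and $G^j$. Lemma \ref{l.diff} gives $d_T(f^j,f)\lesssim\|f^j_0-f_0\|_X$. Thus every subsequence of $m_j=M_I(f^j-f)$ has a further subsequence that tends to zero almost everywhere. Since $m_j\leq G^j+G$,
$$
m_j\leq\min\{m_j,2G\}+|G^j-G| .
$$
By dominated convergence and \eqref{maj}, $m_j\to0$ in $X$. This proves (i).

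\medskip
\noindent\underline{\it Proof of {\rm(ii)}.}
By \eqref{ZX}, we can divide $[0,T]$ into finitely many short intervals on which both solutions have small $Z$ norm. We apply Lemma \ref{l.diff}, with $g=f$ and $\tilde g=\tilde f$, on each interval in turn.

\medskip
\noindent\underline{\it Proof of {\rm(iii)}.}
By \eqref{ZX}, condition \eqref{T} holds with $T=\de_0/3$ whenever $\|f_0\|_X$ is small. Applying (i) a fixed number of times gives the solution on $[0,1]$ and the bound for $E=X$. By \eqref{eq2}, \eqref{R} and \eqref{gainY}, for $t\leq1$,
$$
\|M_{[0,t]}f\|_Y\leq\|f_0\|_Y+C\int_0^t\|M_{[0,s]}f\|_Y\,ds+C\de_2\|M_{[0,1]}f\|_Y .
$$
For small $\de_2$, Gronwall's inequality gives the bound for $E=Y$.
\end{proof}

\section{Proof of global existence}\label{s.glob}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eps_0$ with $2C_1C_2\eps_0\leq\min\{\de_1,\de_2\}$. We show by induction on $N$ that there is an admissible strong solution on $[0,N]$ with $\CA_N\leq\de_1$.

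For $N=1$, Theorem \ref{local}(iii) gives a solution with $\CA_1\leq2C_2\eps_0\leq\de_1$. Suppose that the claim holds for $N$. By Lemma \ref{l.apr}, $\CA_N\leq C_1\eps_0$. We have $\|f(N)\|_X\leq A_{N-1}\leq\de_2$ and $\|f(N)\|_Y\leq D_{N-1}$. Theorem \ref{local}(iii) therefore extends the solution to $[0,N+1]$, with
$$
\CA_{N+1}\leq2C_2\CA_N\leq2C_1C_2\eps_0\leq\de_1 .
$$
The solution is thus global, and Lemma \ref{l.apr} gives \eqref{main.est}. Uniqueness is Theorem \ref{local}(ii). Since $\|f(t)\|_X\leq\de_2$ for all $t$, Theorem \ref{local}(i) applies on consecutive intervals of a fixed length. This gives continuous dependence on every $[0,T]$.
\end{proof}

\section{Nonexistence below the critical regularity}\label{s.sharp}

We use the spreading argument by which Maxwellian lower bounds are proved in \cite{PW,Mou}, and we keep track of the temperature of the resulting tail. Let $Q_{gain}$ be the gain part of $Q$, and let $\mathbf 1_r$ be the indicator function of $\{|\xi|\leq r\}$.

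\begin{lemma}\label{l.spread}
Assume $B_0(\theta)\geq c|\cos\theta|$. For $r\geq1$ and $0<\zeta\leq1/8$,
$$
Q_{gain}(\mathbf 1_r,\mathbf 1_r)(\xi)\gtrsim\zeta^4\qquad\text{if }|\xi|\leq\sqrt2(1-\zeta)r .
$$
\end{lemma}

\begin{proof}
Dilation in velocity produces a factor $r^{3+\ga}\geq1$, so we may take $r=1$. If $|\xi|\leq1/2$, then every collision with $|\xi_*|\leq1/2$ contributes, and the claim is clear.

Let $|\xi|\geq1/2$. Write $\xi',\xi_*'=\frac12(\xi+\xi_*)\pm\frac12|\xi-\xi_*|\mathbf n$. Under $|\cos\theta|d\om$, the vector $\mathbf n$ is uniformly distributed on $\S^2$. If $|\xi_*|\leq\kappa\zeta$ and $|\mathbf n\cdot\xi|\leq\kappa\zeta$, with $\kappa$ a small absolute constant, then
$$
|\xi'|^2,\ |\xi_*'|^2\leq\tfrac12|\xi|^2+C\kappa\zeta\leq1,\qquad|\xi-\xi_*|\geq\tfrac14 .
$$
These pairs $(\xi_*,\mathbf n)$ form a set of measure at least $c\zeta^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
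For $0\leq t\leq1$ let
$$
\overline H(t,\xi)=a\exp\big(t-(2-t)|\xi|^2/64\big).
$$
Fix $a>0$ so small that $\int|\xi-\xi_*|^\ga B_0(\theta)\overline H(t,\xi_*)\,d\xi_*d\om\leq\lr\xi/8$. Since $\overline H$ is a Maxwellian,
\begin{equation}\label{super}
Q_{gain}(\overline H,\overline H)\leq\tfrac18\lr\xi\overline H\leq(1+|\xi|^2/64)\overline H=\pa_t\overline H .
\end{equation}
Let $V\geq1$ be a large constant, chosen below. Take $\varphi\in C_c^\infty(\R^6)$ with $0\leq\varphi\leq1$ and $\varphi=1$ for $|x|\leq5V$, $|\xi|\leq V$. Put
$$
g=\tfrac12\,\mu^{-1/2}\,\overline H(0,\xi)\,\varphi(x,\xi).
$$
The norms of $\la g(\la x,\xi)$ in $X_p$ and in $L^2_\xi H^s_x$, $s\geq0$, are $O(\la^{1-3/p})$ and $O(\la^{s-1/2})$. This proves the last statement of the theorem.

Let $\la\geq2/a$, and suppose that a strong solution $f$ exists on $[0,1/\la]$. With $F=\mu+\mu^{1/2}f$, the function $H(t,x,\xi)=\la^{-1}F(t/\la,x/\la,\xi)$ solves \eqref{B} on $[0,1]$, and
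$$
H(0)=\la^{-1}\mu+\mu^{1/2}g\leq\overline H(0).
$$

\medskip
\noindent\underline{\it Upper bound.}
We claim that $0\leq H\leq\overline H$, that is, $0\leq F(t)\leq\la\overline H(\la t)$. By continuity in $X$, there is a largest $t_0\leq1/\la$ up to which this holds. Suppose $t_0<1/\la$, and run the construction of Theorem \ref{local} from time $t_0$. The functions $h\in\CB$ with $\mu+\mu^{1/2}h(t)\leq\la\overline H(\la t)$ form a closed subset of $\CB$ that contains $0$. By \eqref{pos} and \eqref{super}, this subset is invariant under $\Phi$, so it contains the fixed point. By Theorem \ref{local}(ii), the fixed point is $f$. This contradicts the maximality of $t_0$ and proves the claim. It follows that
\begin{equation}\label{sub}
(\pa_t+\xi\cdot\na_x+\lr\xi)H\geq Q_{gain}(H,H).
\end{equation}

\medskip
\noindent\underline{\it Lower bound.}
Put $r_0=V$ and $r_{n+1}=\sqrt2(1-2^{-n-3})r_n$. The sequence $r_n$ is increasing, and $\frac342^{n/2}V\leq r_n\leq2^{n/2}V$. Let
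$$
\Omega_n=\big\{1-2^{-n}\leq t\leq1,\ \ |x|\leq(1+3\cdot2^{-n/2})V,\ \ |\xi|\leq r_n\big\}.
$$
By \eqref{sub}, $H\geq a_0:=\frac a2e^{-V^2/32-2V}$ on $\Omega_0$. Suppose that $H\geq a_n$ a.e.\ on $\Omega_n$. From a point of $\Omega_{n+1}$, follow the characteristic backwards for a time $2^{-n-1}$. The displacement is at most $2^{-(n+1)/2}V$, so $(t,x)$ stays in the range that defines $\Omega_n$. By \eqref{sub} and Lemma \ref{l.spread},
$$
H\geq a_{n+1}:=c\,2^{-5n}e^{-2V}a_n^2\quad\text{a.e. on }\Omega_{n+1}.
$$
Summing the increments of $2^{-n}\log a_n$, we obtain
$$
a_n\geq\exp\{-2^n(V^2/32+CV)\},
$$
where $C$ is independent of $n$, $V$ and $\la$.

On the shell $\frac122^{n/2}V\leq|\xi|\leq\frac342^{n/2}V$ we have $\mu^{-1/2}\geq\exp(2^nV^2/16)$. Choose $V$ with $V^2/32-CV\geq1$. Then $f\geq\la\exp(2^n)-1$ for $\xi$ in this shell, $|x|\leq V/\la$ and $1-2^{-n}\leq\la t\leq1$. Hence $\|f(t)\|_X$ is unbounded on $[0,1/\la]$, which contradicts $f\in\CX_{1/\la}$.
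\end{proof}

\section{Global existence in the endpoint Besov space}\label{s.besov}

In this section, time ranges over $[0,\infty)$ unless stated otherwise, and $M=M_{[0,\infty)}$. We add the supremum along characteristics to the norms of \cite{DLX}. Put
\begin{align*}
n_q(f)={}&\|\De_qf\|_{L^\infty_tL^2_{x,\xi}}+2^{-q}\|\na_x\FP\De_qf\|_{L^2_{t,x,\xi}}\\
&+\|\nu^{1/2}\{\FI-\FP\}\De_qf\|_{L^2_{t,x,\xi}}+\mathbf 1_{q\geq0}\|M\De_qf\|_{L^2_{x,\xi}},
\end{align*}
and $\CN^s(f)=\sum_{q\geq-1}2^{qs}n_q(f)$. Then $\CE^s_T+\CD^s_T\leq\CN^s$. By the inequalities of Bernstein and Sobolev,
\begin{gather}
\|\nu^{1/2}\De_qf\|_{L^2_{t,x,\xi}}\lesssim n_q(f)\qquad(q\geq0),\label{hi}\\
\|\De_{-1}f\|_{L^\infty_t(X_3\cap X_\infty)}+\|\nu^{1/2}\De_{-1}f\|_{L^2_t(X_6\cap X_\infty)}\lesssim n_{-1}(f).\label{lo}
\end{gather}
Only the first three terms of $n_q$ are needed for these two bounds. We also note that if $(\pa_t+\xi\cdot\na_x+\nu)u=J$, then $\pa_t|u^\#|^2\leq\nu^{-1}|J^\#|^2$. Hence
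\begin{equation}\label{env}
M_{[0,T]}u\leq|u(0)|+\Big(\int_0^T\nu^{-1}|J^\#|^2\,dt\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{l.linB}
If $\FP h=0$, the solution of $(\pa_t+\xi\cdot\na_x+L)f=h$, $f(0)=f_0$, satisfies
$$
n_q(f)\lesssim\|\De_qf_0\|_{L^2_{x,\xi}}+\|\nu^{-1/2}\De_qh\|_{L^2_{t,x,\xi}} .
$$
\end{lemma}

\begin{proof}
For the first three terms of $n_q$, integrate the inequality of Lemma \ref{a.lin} in $t$ and $k$. For the last term, use \eqref{env} with $J=K\De_qf+\De_qh$, together with \eqref{hi}.
\end{proof}

\begin{lemma}\label{l.bilB}
For $1\leq s\leq3/2$,
\begin{equation}\label{tame}
\sum_{q\geq-1}2^{qs}\|\nu^{-1/2}\De_q\Ga(f,g)\|_{L^2_{t,x,\xi}}\lesssim\CN^s(f)\CN^1(g)+\CN^1(f)\CN^s(g).
\end{equation}
Moreover, $f$ satisfies \eqref{H} for every $T$ if $\CN^1(f)$ is small enough.
\end{lemma}

\begin{proof}
The key estimate is that, for $j\geq0$ and uniformly in $(x,\xi)$,
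\begin{equation}\label{line}
\int_0^\infty\!\!\int_{\R^3}|\xi-\xi_*|\,|\De_jf(t,x+t\xi,\xi_*)|^2\,d\xi_*dt\lesssim2^{2j}n_j(f)^2 .
\end{equation}
To prove it, write $\De_jf=\vartheta_j*_x\De_jf$, where $\vartheta_j=2^{3j}\vartheta(2^j\cdot)$ and $\vartheta$ is a Schwartz function. Then
$$
|\De_jf(t,x+t\xi,\xi_*)|^2\lesssim\big(|\vartheta_j|*_x(M\De_jf)^2\big)(x+t(\xi-\xi_*),\xi_*).
$$
The integral of $|\vartheta_j|$ over any line is $O(2^{2j})$, and $|\xi-\xi_*|dt$ is the element of arc length. This gives \eqref{line}.

For $\alpha\in\{\ga,1\}$ we have $\int|\xi-\xi_*|^{2\ga-\alpha}\mu(\xi_*)\,d\xi_*\lesssim\nu(\xi)$. The Cauchy--Schwarz inequality and the collisional change of variables then give
\begin{align}
|\CR u|^2&\lesssim\nu\int|\xi-\xi_*|^\alpha|u(\xi_*)|^2\,d\xi_*,\label{cs0}\\
\|\nu^{-1/2}\Ga(u,v)\|_{L^2_\xi}^2&\lesssim\iint|\xi-\xi_*|^\alpha|u(\xi_*)v(\xi)|^2\,d\xi_*d\xi .\label{cs}
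\end{align}
We claim that for all $j,l\geq-1$,
\begin{equation}\label{jl}
\|\nu^{-1/2}\Ga(\De_jf,\De_lg)\|_{L^2_{t,x,\xi}}\lesssim2^{\min\{j,l\}}n_j(f)n_l(g).
\end{equation}
The right side of \eqref{cs} is symmetric in $u$ and $v$, so we may assume $j\leq l$.

If $j\geq0$, take $\alpha=1$ and replace $x$ by $x+t\xi$. Since $|(\De_lg)^\#|\leq M\De_lg$, the claim follows from \eqref{line}. If $j=-1$, take $\alpha=\ga$ and use $|\xi-\xi_*|^\ga\lesssim\nu(\xi)+\nu(\xi_*)$. Put the factor that carries $\nu^{1/2}$ in $L^2_t$ and the other factor in $L^\infty_t$. In $x$, use $L^\infty\times L^2$ when $l\geq0$. When $l=-1$, use $L^6$ for the weighted factor and $L^3$ for the other. The claim then follows from \eqref{hi} and \eqref{lo}.

Now $\De_q\Ga(\De_jf,\De_lg)=0$ unless $q\leq\max\{j,l\}+3$. By \eqref{jl}, the left side of \eqref{tame} is at most
$$
C\sum_{j,l\geq-1}2^{s\max\{j,l\}+\min\{j,l\}}n_j(f)n_l(g),
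$$
which proves \eqref{tame}.

Finally, \eqref{cs0} and \eqref{line} give $\|(\CR\De_jf)^\#\|_{L^2_t}\lesssim\nu^{1/2}2^jn_j(f)$ for $j\geq0$. By \eqref{R} and \eqref{lo}, $|\CR\De_{-1}f|\lesssim\nu\,n_{-1}(f)$. Thus, for any time interval $I$,
$$
\int_I|\CR f|^\#dt\lesssim\CN^1(f)\big(\nu|I|+(\nu|I|)^{1/2}\big).
$$
If $\CN^1(f)$ is small, this integral is at most $\nu|I|+1$, and \eqref{H} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{besov}]
Given $g$, let $f$ solve $(\pa_t+\xi\cdot\na_x+L)f=\Ga(g,g)$ with $f(0)=f_0$. Both $\Ga(g,g)$ and the difference of two such terms are annihilated by $\FP$. By Lemmas \ref{l.linB} and \ref{l.bilB},
\begin{align*}
\CN^s(f)&\lesssim\|f_0\|_{\widetilde L^2_\xi(B^s_x)}+\CN^1(g)\CN^s(g),\\
\CN^1(f-\tilde f)&\lesssim\|f_0-\tilde f_0\|_{\widetilde L^2_\xi(B^1_x)}+\big(\CN^1(g)+\CN^1(\tilde g)\big)\CN^1(g-\tilde g).
\end{align*}
For small $\eps_1$, the map $g\mapsto f$ is a contraction on a ball $\CN^1\leq C\eps_1$. Its fixed point $f$ is a global distribution solution, and is a Lipschitz function of $f_0$. The iterates that start from $0$ satisfy $\CN^s\leq C\|f_0\|_{\widetilde L^2_\xi(B^s_x)}$. Fatou's lemma then gives \eqref{besov.est}.

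Next let $u$ be any distribution solution with data $f_0$ and $\CE^1_T(u)+\CD^1_T(u)<\infty$. Then $u\in L^\infty(0,T;X_3\cap X_6)$ and $\nu^{1/2}u\in L^2(0,T;X_6)$. By \eqref{holder},
$$
\nu^{-1/2}\{Ku+\Ga(u,u)\}\in L^2(0,T;X).
$$
Hence $u$ solves the equation along almost every characteristic. By \eqref{env} and Minkowski's inequality, $u\in\CX_T$. So $u$ is a strong solution, and in particular so is $f$.

By Lemma \ref{l.bilB}, $f$ satisfies \eqref{H}. Both uniqueness statements now follow from Theorem \ref{local}(ii). Lastly, $\|f_0\|_*\lesssim\eps_1$. If $f_0$ is admissible, then $f$ coincides with the solution of Theorem \ref{main}, and is therefore admissible.
\end{proof}

\section{Appendix}

We collect here the known linear estimates that were used above. The first is Grad's bound; see \cite{Gr,Gl}.

\begin{lemma}\label{a.K}
The operators $K$ and $\CK$ have kernels bounded in absolute value by $C\mathsf k_c$ for some $c>0$, where
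$$
\mathsf k_c(\xi,v)=\frac1{|\xi-v|}\exp\Big(-c|\xi-v|^2-c\frac{(|\xi|^2-|v|^2)^2}{|\xi-v|^2}\Big).
$$
For every $c>0$, $\int\mathsf k_c(\xi,v)\,dv\lesssim\lr\xi^{-1}$.
\end{lemma}

We record some consequences. By Schur's test, $\lr\xi\CK$ and $\nu^{-1}\CK\nu$ are bounded on $L^2_\xi$. By Minkowski's inequality they are bounded on every $X_p$, and the same holds with $K$ in place of $\CK$. Since $\mathsf k_c(\xi,\cdot)$ is bounded in $L^{12/5}$, the operator $\CK$ maps $L^{12/7}_\xi$ into $L^\infty_\xi$. Moreover, for each $\eta>0$ there are finitely many bounded, compactly supported $e_j$ such that
\begin{equation}\label{finite}
\|Kg\|_E\leq\eta\|g\|_E+C_\eta\sum_j\|(g,e_j)\|_{E_x},\qquad E=X,Y .
\end{equation}
Indeed, $\mathbf 1_{|\xi|>R}K$ has norm $O(1/R)$ on every $X_p$. The kernel of $\mathbf 1_{|\xi|\leq R}K$ lies in $L^2(\R^6)$, and can be approximated there by finite sums $\sum_j\tilde e_j(\xi)e_j(v)$ of bounded, compactly supported functions. The $L^2(\R^6)$ norm of the error bounds its operator norm on every $X_p$.

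\begin{lemma}[Castella--Perthame \cite{CP}]\label{a.str}
For $3/2\leq a\leq3$,
\begin{equation}\label{str}
\|U(t)g\|_{L^{4a/3}(\R\times\R^3_x;L^{4a/5}_\xi)}\lesssim\|g\|_{L^a_{x,\xi}} .
\end{equation}
\end{lemma}

For $a=2$ this is the non-endpoint Strichartz estimate in $L^q_tL^r_xL^p_\xi$ with $(q,r,p)=(\frac83,\frac83,\frac85)$. The other cases follow by applying it to $|g|^{a/2}$. The duals of the cases $a=3/2$ and $a=3$ are
\begin{equation}\label{str.d}
\Big\|\int J^\#dt\Big\|_{L^3_{x,\xi}}\lesssim\|J\|_{L^2_{t,x}L^6_\xi},\qquad
\Big\|\int J^\#dt\Big\|_{L^{3/2}_{x,\xi}}\lesssim\|J\|_{L^{4/3}_{t,x}L^{12/7}_\xi}.
\end{equation}

The next lemma is a simple form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{a.av}
If $e(\xi)$ is bounded with compact support, $2\leq p<\infty$ and $q\geq0$, then
$$
\|(1-S_q)(U(t)g,e)\|_{L^p(\R\times\R^3_x)}\leq C_e2^{-q/p}\|g\|_{X_p}.
$$
\end{lemma}

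\begin{proof}
Plancherel's theorem in the component of $\xi$ along $k$ gives
$$
\int_\R\big|(e^{-itk\cdot\xi}\hat g(k),e)\big|^2dt\leq C_e|k|^{-1}\|\hat g(k)\|^2_{L^2_\xi}.
$$
This proves the case $p=2$. The bound for $p=\infty$ is trivial, and we interpolate.
\end{proof}

The last lemma is the Fourier energy estimate for the linearized equation; see \cite{D11}. It follows from \eqref{coer} and the moment equations. Its dyadic version is derived in \cite[Sections 5 and 6]{DLX}.

\begin{lemma}\label{a.lin}
For each $k\in\R^3$ there is a quadratic form $\mathsf E_k(u)\sim\|u\|^2_{L^2_\xi}$ such that every solution of $\pa_tu+ik\cdot\xi\,u+Lu=h$ with $\FP h=0$ satisfies
$$
\frac d{dt}\mathsf E_k(u)+c\|\nu^{1/2}\{\FI-\FP\}u\|_{L^2_\xi}^2+\frac{c|k|^2}{1+|k|^2}\|\FP u\|^2_{L^2_\xi}\leq C\|\nu^{-1/2}h\|^2_{L^2_\xi}.
$$
All constants are independent of $k$. In particular, for some $c>0$,
$$
\|e^{-t(ik\cdot\xi+L)}\|_{L^2_\xi\to L^2_\xi}\lesssim\exp\Big(-\frac{c|k|^2t}{1+|k|^2}\Big).
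$$
\end{lemma}

\end{document}
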